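\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Leading terms and $p$-adic fewnomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
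\keywords{Fewnomials, $p$-adic fields, supervaluations, Kapranov's Lemma, Rolle's theorem, Berkovich curves}

\begin{abstract}
We prove that $n$ polynomial equations in $n$ unknowns over $\Q_p$, $p$ odd, with $n+k$ monomials altogether, have at most $(n+k)^{2^{O(k^2)}}$ isolated roots whose coordinates have first digit $1$. For every fixed $k$ the number of such roots is thus polynomial in $n$, uniformly in $p$, as predicted by the Local Fewnomial Conjecture of Rojas. The earlier bound grows like $n^n$. We do not reach the exponent $O(k)$ which the full conjecture asks for. There are corresponding bounds over all $p$-adic fields and number fields.

The proof fixes leading terms of monomials one after another. It rests on a B\'ezout bound and on a version of Kapranov's Lemma for $p$-adic analytic functions with rational differentials.
\end{abstract}

\maketitle

{\small\tableofcontents}

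\section*{Introduction}

By Descartes' rule, a real polynomial has fewer positive roots than terms, whatever its degree. Khovanskii \cite{Kh} found a bound of this kind for systems. Bihan and Sottile \cite{BS} showed that $n$ real equations in $n$ unknowns, with $n+k$ monomials altogether, have at most $2^{O(k^2)}n^{k-1}$ nondegenerate positive solutions. For fixed $k$ this is a polynomial in $n$.

Over a finite extension $K$ of $\Q_p$, the place of the positive numbers is taken by the elements of \textbf{phase} $1$, i.e., those with first digit $1$. Following \cite{PR}, let $Y_K(n,k)$ denote the largest number of nondegenerate roots, with all coordinates of phase $1$, of such a system over $K$. The case $n=1$ was treated by Lenstra \cite{Le} and by Avenda\~no and Krick \cite{AK}. Rojas \cite{R1} proved that $Y_K(n,k)$ is always finite, building on \cite{DD} and \cite{Li}. For $p$ odd and $n\ge k-1\ge1$, the best published general estimates known to us are
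$$
\Big\lfloor \frac{n+k-1}{k-1}\Big\rfloor^{k-1}\ \le\ Y_{\Q_p}(n,k)\ \le\ \big(O(k^3n\log k)\big)^n,
$$
due to Phillipson and Rojas \cite{PR} and to Rojas \cite{R2}, respectively. They leave open whether the growth in $n$ is polynomial, as it is over $\R$. The Local Fewnomial Conjecture, posed by Rojas in 2007 (cf.\ \cite[\S1.2]{PR}), predicts that it is. More precisely, its upper half asserts the bound $(n+k-1)^{O(\min\{n,k-1\})}$, uniformly for odd $p$.

We prove the polynomial growth, for every $k$. Theorem \ref{main} gives
\begin{equation}\tag{$*$}
Y_{\Q_p}(n,k)\ \le\ (n+k)^{2^{O(k^2)}}\qquad\text{for all odd primes } p .
\end{equation}
Here and below, all $O$-constants are absolute. The theorem counts degenerate isolated roots too, and it covers every $p$-adic field, up to a factor which comes from roots of unity and cannot be omitted. Our exponent is far from linear in $k$, so the conjecture in its full strength remains open.

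We work with leading terms, and borrow some language from Izhakian, Knebusch and Rowen \cite{IKR}. They cover a valuation by a \textbf{supervaluation}, which remembers the leading term of an element. A tie between leading terms is recorded as a ``ghost'', and Kapranov's Lemma becomes the statement that a root produces a ghost. For one equation in one unknown this leaves only a few possible valuations of roots. For a system it need not, since the corner loci of the equations may meet in a set of positive dimension.

We overcome this by going back and forth between values and leading terms. If a function has a constant leading term on a set of roots, then its logarithm is analytic on a single domain containing all of them. Some of our equations thus become analytic equations whose complexity does not depend on the original exponents. A version of Kapranov's Lemma for these equations fixes the value of one more monomial, up to few choices. This in turn fixes its leading term, and the process can be repeated. It ends after $k-1$ rounds.

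In \S1 we provide the starting point of this process. In \S2 we introduce the domains and functions which occur, called \textbf{tubes} and \textbf{primitives}. In \S3 we prove a substitute for Rolle's theorem on $p$-adic curves, with no assumption on $p$ or on the reduction of the curve. It leads in \S4 to a B\'ezout bound for primitives which is polynomial in the degree. Kapranov's Lemma for primitives follows in \S5, and in \S6 we count the roots.

Several ingredients have a history of their own. The passage from $n$ to $k-1$ variables is the Gale duality of \cite{BS}. The induction in \S4, which trades transcendental equations for Jacobians, is Khovanskii's; Gabrielov \cite{Ga} used it for multiplicities. Comparing the Newton polygons of a function and its derivative is the method of Coleman \cite{Co}, carried over to annuli and skeleta in \cite{KRZ} and \cite{CTT}. The iteration at the end of Proposition \ref{cover} imitates Borel's growth lemma. The study of the image of a variety under a valuation goes back to \cite{BG}. For Pfaffian functions in residue characteristic $0$, where transfer from the complex case is available, cf.\ \cite{BCN}.

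\section{Leading terms}

Throughout, $|p|=1/p$, and $\val a:=-\log|a|/\log p$, with $\log$ the real natural logarithm. Let $K\subset\Cp$ be a finite extension of $\Q_p$ with ramification index $e$, valuation ideal $\mm$ and a residue field of $q$ elements. We fix a uniformizer $\pi$.

\begin{defn}
The \textbf{leading term} of $a\in K^*$ is its class $\lt(a)$ in $K^*/(1+\mm)$. If $a=\pi^iu$ with $u$ a unit, the residue class of $u$ is the \textbf{phase} of $a$.
\end{defn}

Both are multiplicative, and $\lt(a)$ is determined by $|a|$ together with the phase of $a$.

\begin{remark}\label{kap}
In the language of \cite[\S10]{IKR}, $\lt$ is the initial strong supervaluation covering $|\ |$. A sum of leading terms equals its largest summand if there is only one of largest value, and is a ghost otherwise. If a Laurent polynomial $\sum c_\alpha z^\alpha$ vanishes at $z$, then $\sum\lt(c_\alpha z^\alpha)$ is a ghost \cite[\S9]{IKR}. Hence $\val z$ lies on one of finitely many hyperplanes, whose normals are differences of exponents. It is this form of Kapranov's Lemma that we generalize in \S5.
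\end{remark}

A ghost says that cancellation is possible. When none occurs, the leading term of the sum can still be recovered.

\begin{lem}\label{sum}
Let $a=\sum a_j$ and $a'=\sum a_j'$ be finite sums in $K$, with $|a|=\max|a_j|>0$. Assume that $\max|a_j|$ and $\max|a_j'|$ are attained on the same set $J$ of indices, and that $\lt(a_j)=\lt(a_j')$ for $j\in J$. Then $\lt(a)=\lt(a')$.
\end{lem}

\begin{proof}
We have $|a_j-a_j'|<|a|$ for every $j$; hence $|a-a'|<|a|$.
\end{proof}

Let $k\ge2$ and $r:=k-1$. Let $\ell_1,\dots,\ell_\nu$ be linear forms spanning the dual of $K^k$, and let $\PP^\circ$ be the set of points of $\PP^r(K)$ at which none of them vanishes.

\begin{defn}\label{mon}
We call a set $S\subset\PP^\circ$ \textbf{monomial} if, after renumbering, $\ell_1,\dots,\ell_k$ is a basis and the following holds.
\begin{enumerate}
\item[M1:] The coordinates $z_j:=\ell_j/\ell_k$ have constant phases on $S$.
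\item[M2:] For every $i\le\nu$ there is some $j(i)\le k$ such that $\lt(\ell_i/\ell_{j(i)})$ is constant on $S$.
\end{enumerate}
\end{defn}

\begin{prop}\label{cells}
$\PP^\circ$ is a union of at most $(q-1)^r(2\nu+1)^{k^2}$ monomial sets. The points at which all quotients $\ell_i/\ell_{i'}$ have phase $1$ are covered by at most $(2\nu+1)^{k^2}$ of them.
\end{prop}

\begin{proof}
For each point of $\PP^\circ$ choose a basis $B$ among the forms for which $|\det B|/\prod_{\ell\in B}|\ell|$ is maximal at this point. There are at most $\nu^k$ bases. Consider the points assigned to one of them, say $\ell_1,\dots,\ell_k$, and write $\ell_i=\sum_jc_{ij}\ell_j$. By Cramer's rule and maximality, $|c_{ij}\ell_j|\le|\ell_i|$ at these points. Thus $|\ell_i|=\max_j|c_{ij}\ell_j|$.

We sort the points by the phases of $z_1,\dots,z_r$ and, for each pair $j<j'\le k$, by the position of $|z_j/z_{j'}|$ relative to the numbers $|c_{ij'}/c_{ij}|$ with $c_{ij}c_{ij'}\ne0$. Each pair admits at most $2\nu+1$ positions. This gives at most the asserted numbers of classes.

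On a class, the set $J_i$ of indices at which $|c_{ij}\ell_j|$ is maximal is constant. Choose $j(i)\in J_i$. For $j\in J_i$ the quotient $\ell_j/\ell_{j(i)}$ has constant value and constant phase, hence a constant leading term. Lemma \ref{sum}, applied to $\ell_i/\ell_{j(i)}=\sum_jc_{ij}\ell_j/\ell_{j(i)}$, gives M2.
\end{proof}

\section{Tubes and primitives}

In the following, $F$ is a complete non-archimedean extension of $\Cp$, and $\Omega$ is such a field which is algebraically closed. Analytic spaces are those of Berkovich \cite{Be1}. ``Affinoid'' means strictly affinoid, and ``smooth'' is meant in the rigid sense, so that a boundary is allowed. We write $\cH(\zeta)$ for the completed residue field of a point $\zeta$. Besides the basic theory we use four standard facts.

\begin{enumerate}
\item[F1:] If $P$ is an isolated zero of an analytic map $\Phi$ from a neighborhood of $P$ in $\Omega^m$ to $\Omega^m$, then $P$ has arbitrarily small neighborhoods which $\Phi$ maps, with finite fibers, onto neighborhoods of $0$ (cf.\ \cite[\S3]{Be2}).

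\item[F2:] A homomorphism of affinoid algebras is finite iff its reduction is finite \cite[\S6.3.5]{BGR}.

\item[F3:] If $z_1,\dots,z_m$ are units on a $\Cp$-affinoid space $Z$, then the image of $Z$ in $\R^m$ under $(\val z_1,\dots,\val z_m)$ is a finite union of polytopes with rational vertices, of dimension at most $\dim Z$ (\cite[\S6]{Be3}, \cite{Du}).

\item[F4:] Let $x$ be a finite morphism from a smooth $\Omega$-curve onto a disc $\{\log|x|<\beta\}$. Let finitely many meromorphic functions be given on the curve, none of them identically zero on a component. Let $\zeta_\tau$ be the Gauss point of $\{\log|x|\le\tau\}$, and $I\subset(-\infty,\beta)$ a compact interval. Then finitely many points cut $I$ into open intervals $I'$, for each of which the preimage of $\{\log|x|\in I'\}$ is a disjoint union of open annuli on which the given functions are units. The skeleta of these annuli are the edges of the finite graph $\Gamma:=x^{-1}\{\zeta_\tau : \tau\in I\}$. Give each edge as its weight the degree of $x$ on the annulus. At a vertex $\xi$ over the interior of $I$, the weights of the arriving edges, and also those of the departing edges, add up to $[\cH(\xi):\cH(x(\xi))]$. (This is simultaneous semistable reduction, cf.\ \cite[\S3]{CTT}.)
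\end{enumerate}

\begin{lem}\label{sard}
Let $f_1,\dots,f_s$ be analytic functions on a smooth $\Omega$-affinoid space. There are arbitrarily small $c_1,\dots,c_s\in\Omega$ such that $df_1,\dots,df_s$ are linearly independent at every point of $\{f_1=c_1,\dots,f_s=c_s\}$.
\end{lem}

\begin{proof}
The zero locus of $df_1$ has finitely many irreducible components. Since the characteristic is $0$, $f_1$ is constant on each of them. Choose $c_1$ different from these constants, and proceed by induction on the smooth affinoid $\{f_1=c_1\}$.
\end{proof}

Let $\T^m$ be the analytic torus over $F$ with coordinates $z_1,\dots,z_m$, and let $\theta_j:=z_j\,\partial/\partial z_j$. The \textbf{degree} of a Laurent polynomial is the largest of the numbers $\|\alpha\|:=\sum|\alpha_j|_\infty$, with $\alpha$ running through its exponents. Here $|\ |_\infty$ is the ordinary absolute value. We fix an integer $D\ge1$ and a real number $\lambda$ with $0<\lambda\le1$.

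\begin{defn}\label{tube} $ $
\begin{enumerate}
\item[a)] A \textbf{tube} of degree $\le D$ consists of finitely many Laurent polynomials $\varphi_l$ and one further Laurent polynomial $Q$, all of degree $\le D$, such that $Q$ has no zero on
$$U:=\{z\in\T^m : |\varphi_l(z)|<1\ \text{for all } l\}.$$
We put $U_\lambda:=\{z\in\T^m:\log|\varphi_l(z)|\le-\lambda\ \text{for all } l\}$.

\item[b)] A \textbf{primitive} of degree $\le D$ is an analytic function $f$ on $U$ such that each $Q\,\theta_jf$ is a Laurent polynomial of degree $\le D$.

\item[c)] An \textbf{equation} of degree $\le D$ is a primitive of degree $\le D$ or a Laurent polynomial of degree $\le D$.

\item[d)] The tube is \textbf{bounded} if, for some $\varepsilon\ne0$, all the functions $\varepsilon z_j$ and $\varepsilon z_j^{-1}$ occur among the $\varphi_l$.
\end{enumerate}
\end{defn}

N.B. There is no restriction on the number of the $\varphi_l$, nor on the size of any coefficients.

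\begin{remark}\label{bdd}
If the tube is bounded, then the $\varphi_l$ define a closed immersion of $\T^m$ into an affine space. If moreover $\exp(-\lambda)\in|F^*|$, then $U_\lambda$ is a smooth affinoid, closed in a polydisc. By adjoining the $\varepsilon z_j^{\pm1}$ with $\varepsilon$ small, we can make any tube bounded without losing a given finite set of rigid points of $U_\lambda$.
\end{remark}

\begin{example}
Let $\Log$ denote the $p$-adic logarithm. If $Q$ is divisible by the $1+\varphi_l$, then $\sum b_l\Log(1+\varphi_l)$ is a primitive, of a degree which does not depend on the constants $b_l$. The exponents of a fewnomial system will enter only as such constants.
\end{example}

\section{A Rolle theorem for curves}

In this section we assume that $|\Omega^*|=\R_{>0}$. The letter $\delta$ denotes an integer $\ge1$, and $0<\omega\le1$.

\begin{defn}
The \textbf{valence} of a meromorphic function $g$ on a smooth curve is the supremum, over $a\in\Omega$, of the number of isolated points of $g^{-1}(a)$.
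\end{defn}

Counting with multiplicities gives the same supremum, since in characteristic $0$ a multiple point splits into simple points when $a$ is moved slightly.

A unit $g$ on an open annulus with coordinate $w$ has the form $g=cw^n(1+\epsilon)$, where $|\epsilon|<1$ everywhere and $\epsilon$ has no constant term. We call $n$ the \textbf{order} of $g$.

\begin{lem}\label{ann}
Let $g$ be a unit of order $n$ on an open annulus.
\begin{enumerate}
\item[i)] The valence of $g$ is at least $|n|_\infty$.
\item[ii)] On the skeleton, $|w\,dg/dw|\le|g|$. If $n\neq0$, then also $|w\,dg/dw|\ge|g|/|n|_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n\ne0$. If $|a|=|c|\rho^n$ for a radius $\rho$ of the annulus, then the Newton polygon of $g-a$ shows that there are $|n|_\infty$ zeros with $|w|=\rho$. This gives i). The operator $w\,d/dw$ multiplies the coefficient of $w^i$ by $i$. Thus ii) follows from $|i|\le1$ and $|n|\ge1/|n|_\infty$.
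\end{proof}

The loss in ii) depends on the order of $g$, which is just what we want to bound. But it enters the next proof only through its logarithm, and so can be absorbed.

\begin{prop}\label{cover}
Let $x$ be a finite morphism of degree $\le\delta$ from a smooth curve $C$ onto the disc $\{\log|x|<\beta\}$. Let $f$ be analytic on $C$ and nonconstant on every component. Assume that $h:=x\,df/dx$ has valence $\le\delta$. Then $f$ has at most $(16\delta^2/\omega)^2$ zeros with $\log|x|\le\beta-\omega$.
\end{prop}

\begin{proof}
a) For $\tau<\beta$ let $V(\tau)\ge1$ be the valence of $f$ on $\{\log|x|\le\tau\}\subset C$. It is finite. Indeed, the norms $\Nm(f-a)$, $a\in\Omega$, taken along $x$, are nonzero elements of one finite dimensional subspace of the Tate algebra of the closed disc. The reductions of the elements of norm $1$ of such a subspace have bounded degree.

b) Let $\tau_1<\tau_2<\beta$, with $\Delta:=\tau_2-\tau_1\le1$. We claim that
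\begin{equation}\label{rec}
V(\tau_1)\ \le\ \delta^2+\frac{\delta}{\Delta}\,\log\big(\delta V(\tau_2)\big).
\end{equation}
Subtracting a constant from $f$ changes neither $h$ nor $V$. So it suffices to bound the number of zeros of $f$ with $\log|x|\le\tau_1$ by the right hand side.

Apply F4 to $f$, $h$ and $I=[\tau_1,\tau_2]$. Since the weights are balanced, there are continuous sections $\gamma_1,\dots,\gamma_d:I\to\Gamma$ of $x$, where $d\le\delta$ is the degree of $x$, such that each edge is used as often as its weight says. Then
\begin{equation}\label{norm}
\log|\Nm f|(\zeta_\tau)=\sum_{i=1}^d\log|f|(\gamma_i(\tau))\qquad(\tau\in I).
\end{equation}
Fix one section $\gamma$, and consider the continuous piecewise affine functions $\phi:=\log|f|\circ\gamma$ and $\psi:=\log|h|\circ\gamma$ on $I$.

On the annulus of an edge, choose $w$ so that the order of $x$ is positive. This order is the weight, and is at most $\delta$. We have
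$$h=\frac{w\,df/dw}{(w\,dx/dw)/x},$$
and on the skeleton the denominator has its value in $[1/\delta,1]$, by Lemma \ref{ann}.ii. The slopes of $\phi$ and $\psi$ are the orders of $f$ and $h$, divided by the weight. Thus Lemma \ref{ann} tells us the following.
\begin{itemize}
\item The slopes of $\psi$ lie in $[-\delta,\delta]$.
\item $\psi\le\phi+\log\delta$ on all of $I$.
\item $\phi\le\psi+\log V(\tau_2)$ on every closed edge on which $\phi$ is not constant.
\end{itemize}
Let $\tau^*\in I$ be minimal such that $\phi$ is constant on $[\tau^*,\tau_2]$. If $\tau^*>\tau_1$, then $\tau^*$ is the end of an edge on which $\phi$ is not constant; hence
\begin{align*}
\phi(\tau_2)=\phi(\tau^*)&\le\psi(\tau^*)+\log V(\tau_2)\\
&\le\psi(\tau_1)+\delta\Delta+\log V(\tau_2)\ \le\ \phi(\tau_1)+\delta\Delta+\log\big(\delta V(\tau_2)\big).
\end{align*}
If $\tau^*=\tau_1$, the resulting bound for $\phi(\tau_2)$ holds trivially.

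Therefore the function \eqref{norm} increases on $I$ by at most $\delta^2\Delta+\delta\log(\delta V(\tau_2))$. On the other hand, it is convex, and its right slope at $\tau_1$ is the number of zeros of $\Nm f$ with $\log|x|\le\tau_1$. This is the number of zeros of $f$ over that disc, counted with multiplicities. We obtain \eqref{rec}.

c) Since $\log y\le\sqrt y$, \eqref{rec} implies $V(\tau_1)\le2\delta^2V(\tau_2)^{1/2}/\Delta$. Put
$$V_j:=V\big(\beta-\omega/2-2^{-j-1}\omega\big),\qquad \kappa:=8\delta^2/\omega .$$
Then $V_j\le\kappa2^jV_{j+1}^{1/2}$ for all $j\ge0$. The $V_j$ are bounded by $V(\beta-\omega/2)<\infty$. Iterating, we conclude that
$$V_0\le\prod_{j\ge0}(\kappa2^j)^{2^{-j}}=4\kappa^2 .\qedhere$$
\end{proof}

We now remove the assumption that a finite projection is given.

\begin{thm}\label{rolle}
Let $C$ be a smooth curve which is a closed analytic subspace of a polydisc $\{\log|y_l|\le\beta,\ 1\le l\le L\}$. Let $f$ be analytic on $C$ and nonconstant on every component. Assume that, for every linear form $x$ in the $y_l$ which is nonconstant on every component, both $x$ and $x\,df/dx$ have valence $\le\delta$ on $C$. Then $f$ has at most $(48\delta^3/\omega)^2$ zeros with $\log|y_l|\le\beta-\omega$ for all $l$.
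\end{thm}

\begin{proof}
Put $u:=\max_l\log|y_l|$, $\omega':=\omega/(2\delta+1)$, and $\beta_i:=\beta-\omega+i\omega'$. For $0\le i\le2\delta$, the band $B_i:=\{\beta_i\le u\le\beta_{i+1}\}\subset C$ is the union of the affinoids
$$B_{il}:=\{\beta_i\le\log|y_l|\le\beta_{i+1},\ |y_{l'}|\le|y_l|\text{ for all }l'\}.$$
Let $x=\sum\alpha_ly_l$ with $|\alpha_l|\le1$. At a Shilov point of $B_{il}$ we have $|x/y_l|=1$, unless the reduction of $(\alpha_1,\dots,\alpha_L)$ lies in a certain proper subspace. There are finitely many such points, and the residue field is infinite. So we can choose $x$ with $|x/y_l|=1$ at all of them, for all $i$ and $l$. Residue classes being Zariski dense, we can also arrange that $x$ is nonconstant on every component of $C$.

Now $x$ has at most $\delta$ zeros, and each lies in at most two bands. Hence some band $B_i$ contains none. The function $y_l/x$ is then analytic on $B_{il}$, and $|y_l/x|\le1$ by the maximum principle. Thus $\log|x|=u$ on $B_i$, while $\log|x|\le u$ everywhere.

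It follows that $x$ maps $C_0:=\{u<\beta_{i+1}\}$ to the disc $\{\log|x|<\beta_{i+1}\}$, and that for $\beta_i\le\tau<\beta_{i+1}$ the preimage of $\{\log|x|\le\tau\}$ is the compact set $\{u\le\tau\}$. Being closed in an open polydisc, $C_0$ has no boundary. So this map is proper with finite fibers, hence finite. We may assume that $C_0$ is not empty. The degree of the map is at most the valence of $x$.

The zeros to be counted lie in $C_0$ and have $\log|x|\le\beta_{i+1}-\omega'$. By Proposition \ref{cover} their number is at most $(16\delta^2/\omega')^2\le(48\delta^3/\omega)^2$.
\end{proof}

\section{A B\'ezout bound for primitives}

For $m\ge1$ we put
$$\mathcal B(m,D,\lambda):=(2D/\lambda)^{120^m}.$$

\begin{thm}\label{bez}
Let a tube of degree $\le D$ in $\T^m$ be given over $\Omega$. Any system of equations of degree $\le D$ has at most $\mathcal B(m,D,\lambda)$ isolated zeros in $U_\lambda(\Omega)$.
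\end{thm}

\begin{proof}
Isolated zeros stay isolated when $\Omega$ is enlarged. So we assume that $|\Omega^*|=\R_{>0}$.

a) Let $N_s(D,\lambda)$ be the supremum, over all tubes of degree $\le D$ in $\T^m$, of the number of isolated zeros in $U_\lambda(\Omega)$ of a system consisting of $s$ primitives and $m-s$ Laurent polynomials, all of degree $\le D$. By the theorem of Kushnirenko and Bernstein, $N_0(D,\lambda)\le(2D)^m$. We claim that, for $1\le s\le m$,
\begin{equation}\label{step}
N_s(D,\lambda)\le(96/\lambda)^2\,\delta^6,\qquad\text{where }\ \delta:=N_{s-1}\big((m+1)D,\lambda/2\big).
\end{equation}
By induction we may assume that $\delta$ is finite.

Write the system as $G_1,\dots,G_{m-1},f$, where $f$ and $s-1$ of the $G_i$ are the primitives. Take finitely many isolated zeros in $U_\lambda$, and make the tube bounded (Remark \ref{bdd}). By Lemma \ref{sard} there are arbitrarily small $c_i$ such that $dG_1,\dots,dG_{m-1}$ are independent along
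$$C:=\{z\in U_{\lambda/2}: G_i(z)=c_i\text{ for all }i\}.$$
By F1, $f$ has an isolated zero on $C\cap U_\lambda$ near each of the chosen points. We discard the components of the smooth curve $C$ on which $f$ is constant, since they carry no isolated zeros.

The $\varphi_l$ embed $C$ in a polydisc. Let $x$ be a linear form in the $\varphi_l$ which is nonconstant on every component. Then $x-a$ is a Laurent polynomial of degree $\le D$; hence $x$ has valence $\le\delta$ on $C$.

For a function $g$, let $J(g)$ be $Q^s$ times the determinant of the matrix with rows $(\theta_jG_1)_j,\dots,(\theta_jG_{m-1})_j,(\theta_jg)_j$. Then $g\mapsto J(g)$ is a nowhere vanishing vector field along $C$, so that
$$h:=x\,df/dx=xJ(f)/J(x).$$
Both $xJ(f)$ and $J(x)$ are Laurent polynomials of degree $\le(m+1)D$. An isolated solution of $h=a$ on $C$ is an isolated zero of the system consisting of the $G_i-c_i$ and $xJ(f)-aJ(x)$. This system contains only $s-1$ primitives. Thus $h$ has valence $\le\delta$ too. Theorem \ref{rolle}, with $\omega=\lambda/2$, now gives \eqref{step}.

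b) Consider an arbitrary system of equations of degree $\le D$. Its members lie in the vector space of primitives of degree $\le2D$. Finitely many of its isolated zeros remain isolated when we replace the system by $m$ generic linear combinations of its members. So it remains to bound $N_m(2D,\lambda)$.

Put $E:=96(2m+2)^m(2D/\lambda)$. In the $m$ applications of \eqref{step}, the factor in front of $\delta^6$ is at most $E^2$, and the final number $N_0$ is at most $E^m$. By induction on the number of steps, $N_m(2D,\lambda)\le E^{(m+1)6^m-1}$. Finally $E\le(2D/\lambda)^{m^2+m+8}$, and $(m^2+m+8)(m+1)6^m\le120^m$.
\end{proof}

\begin{example}
Let $P_1,\dots,P_m$ be polynomials over $\Cp$ in $2m$ variables, of degree $\le D$. Then the system $P_i(x_1,\dots,x_m,\exp x_1,\dots,\exp x_m)=0$ has at most $(2D)^{120^{2m}}$ isolated solutions with all $|x_j|\le|2p|$. To see this, use the coordinates $z_j=\exp x_j$ and $z_j'=1+x_j$, the tube given by the $z_j-1$, the $z_j'-1$ and $Q=1$, the primitives $\Log z_j-z_j'+1$, and $\lambda=1$.
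\end{example}

In \S5 we need to deal also with zero sets of positive dimension.

\begin{cor}\label{comp}
Let a bounded tube of degree $\le D$ in $\T^m$ be given over $F$, with $\exp(-\lambda)\in|F^*|$. Let $W\subset U_\lambda$ be defined by finitely many equations of degree $\le D$ and finitely many inequalities $|\chi_l|\le1$, where the $\chi_l$ are Laurent polynomials of degree $\le D$. Then there is a set $\Sigma$ of rigid points of $W$ which meets every connected component, and for which
$$\sum_{P\in\Sigma}[\cH(P):F]\ \le\ (m+1)\,\mathcal B(m,D,\lambda).$$
\end{cor}

\begin{proof}
Choose $\varpi\in F$ with $\log|\varpi|=-\lambda$. The functions $\varphi_l/\varpi$ and $\chi_l$ embed $W$ as a closed subspace of a unit polydisc. Fix $d$ with $0\le d\le m$, and let $W'$ be an irreducible component of $W$ of dimension $d$.

By F2, the reduction of the algebra of $W'$ is finite over the subring generated by the coordinates, and it has dimension $d$. Apply Noether normalization over the infinite residue field, and then F2 again. We see that $d$ linear forms in the coordinates, with integral coefficients of generic reduction, define a finite map from $W'$ to the unit polydisc of dimension $d$. This map is surjective for reasons of dimension. We choose the same forms for all components of dimension $d$.

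The intersections of these components with other components have images of dimension $<d$. Take an $F$-point $a$ of the polydisc outside these images. Then every component of dimension $d$ contains an isolated point of the fiber of $W$ over $a$. Let $\Sigma$ consist of these points, for all $d$.

Over an algebraically closed $\Omega\supset F$, such a point $P$ splits into $[\cH(P):F]$ points. They are isolated zeros of the equations of $W$ together with $d$ more Laurent polynomials of degree $\le D$, since the inequalities define a neighborhood of each $\Omega$-point which satisfies them. Now apply Theorem \ref{bez} for each $d$.
\end{proof}

\section{Kapranov's Lemma for primitives}

In this section we work over $\Cp$, and assume that $\lambda\in\Q\log p$. We fix a bounded tube of degree $\le D$ in $\T^m$, and the zero set $Z\subset U_\lambda$ of finitely many equations of degree $\le D$. Let $X\subset\R^m$ be the image of $Z$ under $\val=(\val z_1,\dots,\val z_m)$.

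By F3, $X$ is a finite union of rational polytopes. Let $\cA$ be the set of maximal members among their affine spans. Then $X$ is covered by the $A\in\cA$, and each of these has dimension at most $\dim Z$. The other spans meet $A$ in subspaces of smaller dimension. So there is an open set $O_A\subset\R^m$ with
\begin{equation}\label{open}
X\cap O_A=A\cap O_A\ne\emptyset.
\end{equation}
The \textbf{direction} of an affine subspace is the linear subspace parallel to it.

We put $H:=(m+1)\mathcal B(m,D,\lambda)$.

\begin{lem}\label{height}
Every $A\in\cA$ is defined by equations $\mu\cdot w=\gamma$, where $\gamma\in\Q$ and $\mu\in\Z^m$ has all its entries in $[-H,H]$.
\end{lem}

\begin{proof}
Let $I$ be a set of indices such that the $w_i$, $i\in I$, are coordinates on $A$. Then $A$ is defined by one equation
$$\mu_jw_j+\sum_{i\in I}\mu_iw_i=\gamma\qquad(\mu_j\ne0)$$
for each $j\notin I$, with coprime integer coefficients. If $\mu_i\neq0$, we may exchange $i$ and $j$, and we get the same equation for the new set of coordinates. So it suffices to prove that $|\mu_j|_\infty\le H$.

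Choose $w\in A\cap O_A$ such that $1$ and the $w_i$, $i\in I$, are linearly independent over $\Q$. Choose $\zeta\in Z$ with $\val\zeta=w$. The image $\eta$ of $\zeta$ in the torus with coordinates $z_i$, $i\in I$, is a monomial point, and $F:=\cH(\eta)$ has the value group $\val F^*=\Q+\sum_{i\in I}\Z w_i$. Since the coefficients are coprime, $w_j$ has order $|\mu_j|_\infty$ modulo this group.

The fiber $W$ of $Z$ over $\eta$ contains $\zeta$. It is defined over $F$ by the equations of $Z$ and the equations $z_i=z_i(\eta)$, $i\in I$. By \eqref{open}, $w$ is an isolated point of $\val W$. Hence $\val$ is constantly $w$ on the connected component of $\zeta$ in $W$. By Corollary \ref{comp}, this component contains a rigid point $P$ with $[\cH(P):F]\le H$. Since $\val z_j(P)=w_j$, the ramification index of $\cH(P)$ over $F$ is at least $|\mu_j|_\infty$.
\end{proof}

Thus there are few directions. To count parallel members of $\cA$, we look at the translates of a small generic configuration which are contained in $X$.

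\begin{lem}\label{parallel}
Let $m':=m(m+1)$. At most $(m'+1)\mathcal B(m',(m+1)D,\lambda)$ members of $\cA$ have a given direction $\sigma$.
\end{lem}

\begin{proof}
a) There exist arbitrarily small rational vectors $a_0,\dots,a_m\in\sigma$ with the following property: If $y\in\R^m$ and $y+a_i\in X$ for all $i$, then $y$ lies in a member of $\cA$ whose direction contains $\sigma$.

Indeed, let $A_0,\dots,A_m$ be members of $\cA$, not necessarily distinct, none of whose directions contains $\sigma$. Choose linear forms $L_i$ such that $L_i$ is constant on $A_i$ and does not vanish identically on $\sigma$. There is a nontrivial relation $\sum c_iL_i=0$. If $y+a_i\in A_i$ for all $i$, then
$$\sum c_iL_i(a_i)=\sum c_iL_i(A_i).$$
This confines $(a_0,\dots,a_m)$ to a proper affine subspace of $\sigma^{m+1}$. We avoid the finitely many subspaces which arise in this way. Then some $y+a_i$ lies in a member whose direction contains $\sigma$, and so does $y$.

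b) We take the $a_i$ so small that, for each $A\in\cA$ of direction $\sigma$, there is some $y_A\in A$ with $y_A+a_i\in A\cap O_A$ for all $i$. Let $W\subset Z^{m+1}$ be defined by the conditions
$$\val z^{(i)}-\val z^{(0)}=a_i-a_0\qquad(1\le i\le m),$$
where $z^{(i)}$ is the tuple of coordinates on the $i$-th factor. These conditions are inequalities $|\chi|\le1$ for monomials $\chi$ of degree $2$. The functions $\varphi_l(z^{(i)})$ and the product of the $Q(z^{(i)})$ form a bounded tube of degree $\le(m+1)D$ in $\T^{m'}$, on which $Z^{m+1}$ is given by equations of degree $\le(m+1)D$. By Corollary \ref{comp}, the number of connected components of $W$ is at most the asserted bound.

c) Consider the continuous map $W\to\R^m/\sigma$ given by $\val z^{(0)}-a_0$. By a), its image lies in the union $Y$ of the affine subspaces $A'/\sigma$, where $A'$ runs through the members of $\cA$ whose direction contains $\sigma$. Let $A\in\cA$ have direction $\sigma$. The point $A/\sigma$ belongs to the image, since all $y_A+a_i$ lie in $X$. By the maximality of $A$, it lies on no other $A'/\sigma$, and so is an isolated point of $Y$. Hence some connected component of $W$ is mapped onto this point. Different $A$ give different components.
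\end{proof}

\begin{thm}\label{kapranov}
The set $\val Z$ is covered by at most $(2D/\lambda)^{2^{O(m^2)}}$ affine subspaces of dimension $\le\dim Z$. Each of them is defined by equations $\mu\cdot w=\gamma$ with $\mu\in\Z^m$ and $\|\mu\|\le(2D/\lambda)^{2^{O(m)}}$.
\end{thm}

\begin{proof}
By Lemma \ref{height} we have $\|\mu\|\le mH$, and there are at most $(2H+1)^{m^2}$ directions. Now apply Lemma \ref{parallel} to each of them.
\end{proof}

\section{Fewnomial systems}

We return to the field $K$ and the notation of \S1. We choose $\lambda\in\Q\log p$ with $1/(2e)\le\lambda\le(\log2)/e$. Then $\log|a|\le-\lambda$ for every $a\in\mm$. We extend $\Log$ to a homomorphism $\Cp^*\to\Cp$ by putting $\Log p=0$.

Let $\Lambda$ be a subgroup of rank $r$ of $\{b\in\Z^\nu:\sum b_i=0\}$. For $b\in\Lambda$, the product $g_b:=\prod\ell_i^{b_i}$ is a rational function on $\PP^r$. By a \textbf{solution} we mean a point of $\PP^\circ$ which is an isolated point, over $\Cp$, of the variety
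\begin{equation}\label{gale}
g_b=1\qquad(b\in\Lambda).
\end{equation}
There are finitely many solutions.

\begin{defn}
Let $0\le t\le r$ and $D\ge\nu$. A monomial set $S$ of solutions has \textbf{type} $(t,D)$ if there are linearly independent $\mu_1,\dots,\mu_t\in\Z^r$ with $\|\mu_l\|\le D$ such that every $\lt(z^{\mu_l})$ is constant on $S$. Here $z=(z_1,\dots,z_r)$ is as in Definition \ref{mon}.
\end{defn}

\begin{prop}\label{refine}
Let $S$ have type $(t,D)$.
\begin{enumerate}
\item[a)] If $t=r$, then $S$ has at most $(eD)^{2^{O(r)}}$ elements.
\item[b)] If $t<r$, then $S$ is a union of at most $(eD)^{2^{O(r^2)}}$ sets of type $(t+1,D')$, where $D'\le(eD)^{2^{O(r)}}$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $S$ is not empty. Notice that $2D/\lambda\le4eD\le(eD)^3$.

Choose $c_i,c_l'\in K^*$ representing the constant leading terms, and write
$$\ell_i/\ell_{j(i)}=c_i(1+\varphi_i)\quad(i\le\nu),\qquad z^{\mu_l}=c_l'(1+\psi_l)\quad(l\le t).$$
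The $\varphi_i$ and $\psi_l$ are Laurent polynomials in $z$ of degree $\le D$, and on $S$ they take values in $\mm$. Together with $Q:=\prod_i(\ell_i/\ell_k)$ they form a tube of degree $\le D$ in $\T^r$ over $\Cp$. We have $S\subset U_\lambda$. We make the tube bounded, preserving this inclusion.

Define a linear map $b\mapsto\bar b$ from $\Lambda$ to $\Z^r$ by $z^{\bar b}=\prod_iz_{j(i)}^{b_i}$, where $z_k=1$. Then
\begin{equation}\label{fact}
g_b=z^{\bar b}\prod_i\big(c_i(1+\varphi_i)\big)^{b_i}.
\end{equation}
Let $M\subset\Q^r$ be the span of the $\mu_l$, and let $\Lambda_M:=\{b\in\Lambda:\bar b\in M\}$. If $b\in\Lambda_M$, say $\bar b=\sum\rho_l\mu_l$ with $\rho_l\in\Q$, then
$$f_b:=\sum_l\rho_l\big(\Log c_l'+\Log(1+\psi_l)\big)+\sum_ib_i\big(\Log c_i+\Log(1+\varphi_i)\big)$$
is analytic on $U$. By \eqref{fact} it agrees with $\Log g_b$ at the $\Cp$-points of $U$. In particular it vanishes on $S$, and
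$$\theta_jf_b=\sum_ib_i\,\frac{\theta_j(\ell_i/\ell_k)}{\ell_i/\ell_k}.$$
So $f_b$ is a primitive of degree $\le\nu\le D$, whatever the size of $b$.

Let $s$ be the rank of $\Lambda_M$. The image of $\Lambda$ in $\Q^r/M$ has rank $r-s$; hence $s\ge t$. Choose linearly independent $b^1,\dots,b^r\in\Lambda$, the first $s$ of which lie in $\Lambda_M$. They generate a subgroup of finite index. Since $1$ is isolated among the roots of unity, and $\Log$ is injective near $1$, every point of $S$ is an isolated zero of the locally analytic map
$$\Phi:=(\Log g_{b^1},\dots,\Log g_{b^r}).$$

a): Here $s=r$. So $S$ consists of isolated zeros of the primitives $f_{b^1},\dots,f_{b^r}$, and Theorem \ref{bez} applies.

b): By M1, the phase of any monomial $z^\mu$ is constant on $S$. Therefore $\lt(z^\mu)$ is constant on every subset of $S$ on which $\mu\cdot\val z$ is constant. It suffices to cover $S$ by few subsets, on each of which this holds for some $\mu\notin M$ with $\|\mu\|$ small.

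Assume first that $s=t$. Then $M$ and the vectors $\bar b$ together span $\Q^r$. By \eqref{gale} and \eqref{fact}, each $\bar b\cdot\val z$ is constant on $S$, and so is each $\mu_l\cdot\val z$. Thus $\val z$ is constant on $S$, and we take for $\mu$ a coordinate vector outside $M$.

Assume now that $s>t$. By Lemma \ref{sard} there are arbitrarily small constants $\varepsilon_1,\dots,\varepsilon_s$ such that
$$Z:=\{z\in U_\lambda: f_{b^j}(z)=\varepsilon_j\ \text{ for }1\le j\le s\}$$
has dimension at most $r-s$. By F1, applied to $\Phi$, we can arrange that $Z$ has a point in a prescribed neighborhood of each point of $S$. Since $\val$ is locally constant on $\Cp$-points, $\val S\subset\val Z$.

By Theorem \ref{kapranov}, $\val S$ is covered by at most $(eD)^{2^{O(r^2)}}$ affine subspaces of dimension $\le r-s<r-t$, whose defining vectors have $\|\mu\|\le(eD)^{2^{O(r)}}$. The defining vectors of such a subspace span a space of dimension $>t$. So one of them lies outside $M$.
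\end{proof}

\begin{cor}\label{count}
A monomial set of solutions has at most $(e\nu)^{2^{O(r^2)}}$ elements.
\end{cor}

\begin{proof}
The set has type $(0,\nu)$. Apply Proposition \ref{refine}.b $r$ times, and then part a). Each round raises $eD$ to a power $2^{O(r)}$; hence $eD\le(e\nu)^{2^{O(r^2)}}$ throughout. The product of the $r+1$ resulting bounds is again of the form $(e\nu)^{2^{O(r^2)}}$.
\end{proof}

We can now prove our main result. Let $w$ be the number of roots of unity in $K$, and $w_p$ the number of those whose order is a power of $p$. A root of a system is called \textbf{isolated} if it is isolated over an algebraic closure. Nondegenerate roots are isolated.

\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. Let $n\ge1$ and $k\ge2$. Let a system of $n$ Laurent polynomials in $n$ variables over $K$ be given, in which altogether at most $n+k$ monomials occur. Put $N:=\big(e(n+k)\big)^{2^{ck^2}}$.
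\begin{enumerate}
\item[i)] At most $w_p^{\,n}N$ isolated roots in $(K^*)^n$ have all coordinates of phase $1$.
\item[ii)] There are at most $w^n(q-1)^{k-1}N$ isolated roots in $(K^*)^n$.
\end{enumerate}
In particular, $Y_{\Q_p}(n,k)\le(n+k)^{2^{ck^2}}$ for every odd prime $p$.
\end{thm}

\begin{proof}
Let $\nu:=n+k$. Write the system as $\sum_iC_{li}x^{a_i}=0$, with distinct $a_1,\dots,a_\nu\in\Z^n$, allowing zero columns in the matrix $C$. We may assume that there is an isolated root. Then $C$ has rank $n$. Moreover the differences $a_i-a_1$ span $\Q^n$, since otherwise the set of roots would be stable under a torus of positive dimension.

Identify the kernel of $C$ with $K^k$, and let $\ell_1,\dots,\ell_\nu$ be the restrictions to it of the coordinates of $K^\nu$. The group
$$\Lambda:=\Big\{b\in\Z^\nu:\ \sum b_i=0,\ \ \sum b_ia_i=0\Big\}$$
has rank $\nu-n-1=r$. The map $\iota:x\mapsto(x^{a_1}:\dots:x^{a_\nu})$ is an isogeny from the $n$-dimensional torus onto the subtorus of $\PP^{\nu-1}$ given by $u^b=1$, $b\in\Lambda$. The roots of the system form the preimage of $\PP(\ker C)=\PP^r$. As $\iota$ is finite and surjective, it maps isolated roots in $(K^*)^n$ to solutions of \eqref{gale}. If $x$ has phase $1$, then so have all quotients $\ell_i/\ell_{i'}$ at $\iota(x)$.

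By Proposition \ref{cells} and Corollary \ref{count}, for $c$ large enough the isolated roots have at most $(q-1)^rN$ images, and those of phase $1$ at most $N$ images. Two roots in $(K^*)^n$ with the same image differ by an $n$-tuple of roots of unity in $K$. If both have phase $1$, these roots of unity lie in $1+\mm$, and so their orders are powers of $p$. This gives i) and ii). For $K=\Q_p$ with $p$ odd we have $e=w_p=1$.
\end{proof}

\begin{cor}
Let $K_0$ be a number field of degree $d$ containing $w_0$ roots of unity. A system over $K_0$ as in Theorem \ref{main} has at most
$$w_0^{\,n}\;2^{d(k-1)}\,\big(d(n+k)\big)^{2^{ck^2}}$$
isolated roots in $(K_0^*)^n$.
\end{cor}

\begin{proof}
Embed $K_0$ in a $2$-adic completion, for which $e\le d$ and $q\le2^d$. Count the images under $\iota$ as before. Each of them has at most $w_0^n$ preimages in $(K_0^*)^n$.
\end{proof}

\begin{remarks} $ $
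\begin{enumerate}
\item[i)] The factors $w_p^n$ and $w^n$ are needed, as the systems $x_j^{w_p}=1$ and $x_j^{w}=1$, $1\le j\le n$, show.

\item[ii)] Combining $(*)$ with the lower bound of \cite{PR}, we see that for fixed $k\ge2$ and odd $p$ the number $Y_{\Q_p}(n,k)$ grows polynomially in $n$, with an exponent between $k-1$ and $2^{O(k^2)}$. The Local Fewnomial Conjecture asks for an exponent $O(k)$. Our argument cannot give this as it stands, because every application of Theorem \ref{rolle} raises the count to a fixed power.

\item[iii)] The inequality $|n|\ge1/|n|_\infty$ in Lemma \ref{ann} has no substitute in positive characteristic. So we obtain nothing on the question, recorded in \cite{PR}, whether $Y_{\mathbb F_q((t))}(n,k)$ is finite for $n\ge2$.
\end{enumerate}
\end{remarks}

\end{document}
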